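# Lattices whose Epstein zeta function has no positive real zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sarnak and Strömbergsson asked whether, in high dimension, there are lattices whose Epstein zeta function has no zeros in $(0,\infty)$. We show that there are, in every sufficiently large dimension $n$, and that they have Haar measure $n^{-3/8}$ up to powers of $\log n$. We also determine the limit law of the Epstein zeta function at and near its central point, answering a question of Södergren. The proof extends Klartag's form of Schmidt's sieve to a lattice and its dual simultaneously, and combines it with Stein's method on the space of lattices.

## 1. Results

Let $L\subset\mathbb R^n$ be a Haar-random lattice of covolume one, $L^*$ its dual, and $\omega_n$ the volume of the unit ball. The Epstein zeta function
$$E(L,s)=\sum_{v\in L\setminus 0}|v|^{-2s}\qquad(\operatorname{Re}s>n/2)$$
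continues meromorphically, with one pole at $n/2$, and $E(L,0)=-1$. So it has no positive real zero exactly when it is negative on $(0,n/2)$.

**Previous work.** Sarnak and Strömbergsson [SaS] observed that a lattice minimizing $E(\cdot,s)$ for all $0<s<n/2$ must have this property. They asked whether any lattice has it when $n$ is large. To my knowledge, examples were known in only finitely many dimensions. The strongest related results are the following.

- Södergren [Sö] found the limit law of the normalized $E(L,cn)$ for fixed $c\in(\frac14,\frac12)$. He showed that negativity on $[cn,n/2)$ has positive limiting probability, but that the probability of negativity on $(0,n/2)$ tends to zero. He left open both the existence question and the limit law at $s=n/4$. The latter is restated as open in [StS2].
- Strömbergsson and Södergren proved a central limit theorem for lattice point counts in sets of subexponential volume [StS1]. They also proved that the normalized vector lengths of $L$ and $L^*$ converge weakly to independent Poisson processes [StS2].
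- Klartag [K], building on Rogers, Schmidt and Kim, proved Poisson approximation in total variation for $L$ alone, up to volume $cn$.

**New results.** Throughout, $c,C>0$ are absolute constants and $n$ is sufficiently large.

**Theorem 1.** We have
$$n^{-3/8}(\log n)^{-C}\le \mathbb P\big(E(L,s)<0\text{ for all }0<s<n/2\big)\le n^{-3/8}(\log n)^{C}.$$
In particular, in every sufficiently large dimension there are lattices whose Epstein zeta function has no zeros in $(0,\infty)$.

**Theorem 2.** As $n\to\infty$, in distribution and uniformly for $u$ in compact subsets of $\mathbb R$,
$$\frac{\omega_n^{-1/2-2u/n}}{\sqrt{2n}}\,E\Big(L,\frac n4+u\Big)\longrightarrow\int_0^{1-\log2}e^{-2ut}\,dB(t),$$
where $B$ is a standard Brownian motion. In particular, $E(L,n/4)/\sqrt{2(1-\log 2)\,n\,\omega_n}$ is asymptotically standard normal.

**Theorem 3.** Let $1\le V\le cn$. Record the numbers $\omega_n|v|^n\le V$, one for each pair $\pm v$ of nonzero vectors, for $L$ and for $L^*$. The resulting pair of processes is within total variation distance $Ce^{-cn}$ of two independent Poisson processes of intensity $\frac12$ on $[0,V]$.

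**Method.** The key idea of [K] is that inclusion–exclusion needs only linearly independent tuples and tuples with one relation. We apply it twice: to $L$ conditioned on a tuple of dual vectors, and then to $L^*$. This gives Theorem 3, which controls the short vectors.

Longer vectors, up to volume about $(e/2)^{n/2}$, are replaced by Brownian motions independent of the short vectors. For this we use Stein's method with the Laplacian, an idea of Meckes [M]. The error probability is $O(n^{-2/5})$, which is smaller than the probability we want to detect. What remains is the Gaussian persistence problem that arises for random polynomials [DPSZ].

**Rogers' formula.** We use the following form of it ([R]; see [StS2, §§1–2]). If $k<n$ and $\rho$ is a nonnegative Borel function or a Schwartz function, then
$$\mathbb E\sum_{v\in L^k}\rho(v)=\rho(0)+\sum_{r=1}^k\sum_A\int_{(\mathbb R^n)^r}\rho(zA^{\mathsf T})\,dz.\tag{1}$$
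Here $A$ runs over $k\times r$ basis matrices, one for each primitive rank $r$ sublattice of $\mathbb Z^k$. In particular, linearly independent $k$-tuples have Lebesgue intensity. Recall also that $L^*$ has the same law as $L$.

## 2. The sieve for a lattice and its dual

In this section we prove Theorem 3. Let $\Xi\subset\mathbb R^n$ be finite, and let $\psi\ge0$ be a function of finite sets that vanishes on linearly dependent sets. The lower bound in Klartag's sieve [K, Proposition 3.1] states that, for odd $r_0$,
$$\psi(\Xi)1_{|\Xi|=k}\ge\sum_{r=0}^{r_0}(-1)^r\sum_X\ \sum_{Y\subset X,\,|Y|=k}\psi(Y).$$
Here $X$ runs over the $(k+r)$-subsets of $\Xi$ that are independent when $r$ is even, and that have rank at least $|X|-1$ when $r$ is odd.

For a function $\varphi$ of finite sets with values in $[0,1]$, put
$$\varphi^\flat(X)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}\varphi(Y),$$
so that $|\varphi^\flat(X)|\le2^{|X|}$. Apply the sieve to $\varphi$ restricted to independent sets, with $k+r_0\in\{M-1,M\}$, and sum over $k<M$. This gives
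$$\varphi(\Xi)\ge\sum_{\substack{X\subset\Xi\text{ independent}\\|X|<M}}\varphi^\flat(X)-2^MI_M(\Xi)-\sum_{\ell\le M}2^\ell D_\ell(\Xi),\tag{2}$$
where $I_\ell$ and $D_\ell$ count the $\ell$-subsets of rank $\ell$ and $\ell-1$ respectively.

Take $M=\lfloor\kappa n\rfloor$, with $\kappa$ a small absolute constant. Let $\mathfrak B$ be the centred ball of volume $V\ge1$. Its radius satisfies $R^2\ge n/(2\pi e)$. Choose a Borel set $S$ with $\mathfrak B\setminus0=S\sqcup(-S)$.

**Step 1: conditioning on dual vectors.** Let $w=(w_1,\dots,w_k)$ be linearly independent, with $0\le k\le M$, and put $d=\det(w_i\cdot w_j)^{1/2}$. Define a law $\mathbb P_w$ on lattices as follows. Take a Haar-random lattice $L_0\subset w^\perp$ of covolume $d$. Choose $u_i$ independently and uniformly modulo $L_0$ in $\{u:u\cdot w_j=\delta_{ij}\ \forall j\}$. Set $L=L_0+\sum\mathbb Zu_i$.

This is the probability measure, invariant under the stabilizer of $w$, on the lattices for which $w$ extends to a basis of $L^*$. Unfolding therefore gives
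$$\mathbb E\sum_{w\text{ primitive in }L^*}\Psi(w,L)=\zeta_k^{-1}\int\mathbb E_w\Psi(w,L)\,dw.\tag{3}$$
The constant is that of Macbeath and Rogers (see [StS2, §2]): $\zeta_k=\prod_{j=0}^{k-1}\zeta(n-j)=1+O(2^{-n/2})$.

Let $\mu_w$ be $1/d$ times Lebesgue measure on the layers of $\{v:v\cdot w_i\in\mathbb Z\ \forall i\}$. We claim that under $\mathbb P_w$, *linearly independent $\ell$-tuples of $L$ have intensity $\mu_w^{\otimes\ell}$, for $\ell\le M$.*

To see this, fix the integer matrix $(w_i\cdot v_j)$. Acting on the tuple by $GL_\ell(\mathbb Z)$, we may assume that the first $p$ columns of this matrix are independent and the others vanish. The tuple is then independent exactly when its last $\ell-p$ vectors, which lie in $L_0$, are independent. Given $L_0$, the first $p$ vectors range over independent uniform cosets of $L_0$ in their layers. Average over these cosets and apply (1) to $L_0$.

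**Step 2: $\mu_w$ is radially close to Lebesgue measure.** Call $w\in S^k$ *good* if $|\sum t_iw_i|\ge R|t|/2$ for all $t\in\mathbb R^k$.

All but an $e^{-cn}$ fraction of $S^k$ is good. Indeed, up to signs, a uniform tuple is $w_i=r_ig_i/|g_i|$ with $g_i$ standard Gaussian vectors. Outside an event of exponentially small probability, $r_i\ge0.9R$, $|g_i|\le1.1\sqrt n$, and the least singular value of $(g_1,\dots,g_k)$ is at least $0.7\sqrt n$.

Let $\nu=n/2-1$. The average of $e^{iz\xi_1}$ over the unit sphere is $\Omega(z)=\Gamma(\nu+1)(2/z)^\nu J_\nu(z)$. The positive zeros $j_{\nu,l}$ of $J_\nu$ exceed $\nu$ and satisfy $\sum_l j_{\nu,l}^{-2}=1/(2n)$. So the product formula gives $0\le\Omega(z)\le e^{-z^2/(2n)}$ for $0\le z\le\nu$. For $z\ge\nu$, the bound $|J_\nu|\le1$ gives $|\Omega(z)|\le C\sqrt n\,(2\nu/(ez))^\nu$. Together these imply
$$|\Omega(z)|\le(2q)^{-cn}\qquad(q\ge1,\ z\ge nq/30).$$

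Let $w$ be good and $u\in\mathbb R^n$. Let $f$ be a continuous function of $|v-u|$, compactly supported in $|v-u|>R/5$. Poisson summation across the layers gives
$$\int f\,d\mu_w=\sum_{j\in\mathbb Z^k}\hat f\Big(\sum_i j_iw_i\Big).$$
If $\|j\|_\infty=q$ and $r>R/5$, then $2\pi r|\sum j_iw_i|\ge nq/30$. Hence, for $\kappa$ small,
$$\Big|\int f\,d\mu_w-\int f\,dv\Big|\le\|f\|_1\sum_{q\ge1}(2q+1)^k(2q)^{-cn}\le e^{-c'n}\|f\|_1 .$$
This inequality between radial measures extends to Borel $f$.

The ball of radius $R/4$ about $u$ can be translated along $w^\perp$ into the shell $R/4\le|v-u|\le3R/4$. So its $\mu_w$-measure is at most $2(3/4)^nV$. We conclude that, for good $w$:

(a) every ball of radius $0.97R$ has $\mu_w$-measure at most $e^{-cn}V$;

(b) the images of $\mu_w|_S$ and $dv|_S$ under $v\mapsto|v|$ differ by at most $e^{-cn}V$ in total variation. In particular, $\mu_w(S)\le V$.

**Step 3: tuples with one relation.** For good $w$ and $\ell\le M$, we claim that
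$$\mathbb E_wD_\ell(L\cap S)\le e^{-cn}V^\ell/\ell!.\tag{4}$$
An ordered tuple of rank $\ell-1$ has a primitive relation $a\in\mathbb Z^\ell$. It is uniquely of the form $zA^{\mathsf T}$, where $z\in L^{\ell-1}$ is independent and $A$ is a fixed basis matrix of $a^\perp\cap\mathbb Z^\ell$. The maximal minors of $A$ are $\pm a_i$. By Step 1 and a change of variables along the layers, a relation with $\|a\|_\infty=q$ contributes at most $q^{-(n-k)}V^{\ell-1}$.

If $q=1$, the relation has at least three nonzero entries, because the vectors are distinct elements of $S$. It then contributes at most
$$V^{\ell-3}\sup_u\ \mu_w^{\otimes2}\{(v,v')\in\mathfrak B^2:u+v+v'\in\mathfrak B\}\le Ce^{-cn}V^{\ell-1}.$$
Here we used (a): either $|u+v|\le R/2$, or $v'$ lies in the ball of radius $\sqrt{15}R/4<0.97R$ about $-(u+v)/2$. There are at most $(2q+1)^\ell$ relations of height $q$, so (4) follows for $\kappa$ small. We now fix $\kappa$.

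**Step 4: sieving $L$.** A Poisson process $\Pi_w$ of intensity $\mu_w|_S$ satisfies
$$\mathbb E\varphi(\Pi_w)=\sum_{\ell\ge0}\frac1{\ell!}\int_{S^\ell}\varphi^\flat\,d\mu_w^{\otimes\ell}.$$
Also $\sum_{\ell\ge M}(2V)^\ell/\ell!\le e^{-M+2eV}$. So (2), Step 1 and (4) give, for good $w$,
$$\mathbb E_w\varphi(L\cap S)\ge\mathbb E\varphi(\Pi_w)-Ce^{-cn+CV}.$$
Applying this to $1-\varphi$ gives the reverse inequality.

Write $[X]$ for the multiset of lengths of $X$, and let $\Pi,\Pi'$ be independent Poisson processes of intensity one on $S$. By (b), the $\mathbb P_w$-law of $[L\cap S]$ is within $Ce^{-cn+CV}$ of the law of $[\Pi]$ in total variation.

**Step 5: sieving $L^*$.** Let $\Phi$ be a measurable function of two multisets, with values in $[0,1]$. Apply (2) to $\Xi=L^*\cap S$ and the random function $\varphi(Y)=\Phi([L\cap S],[Y])$. Put $\bar\varphi(Y)=\mathbb E\Phi([\Pi],[Y])$.

By (3) and Step 4, the expected contribution of the independent $k$-subsets, for $k<M$, is
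$$\frac1{k!}\int_{S^k}\bar\varphi^\flat\,dw+O\Big(e^{-cn+CV}\frac{(2V)^k}{k!}\Big).$$
For tuples that are not good or not primitive, we used only $|\varphi^\flat|\le2^k$. The other terms of (2) are bounded as in Step 4, using (4) with $w$ empty. Thus
$$\mathbb E\Phi([L\cap S],[L^*\cap S])\ge\mathbb E\Phi([\Pi],[\Pi'])-Ce^{-cn+CV}.$$
Apply this also to $1-\Phi$, and take $V/n$ small. This proves Theorem 3. ∎

## 3. Second and fourth moments

From now on put
$$m=n/4,\qquad x=x(v)=\log(\omega_n|v|^n),\qquad y=\pi|v|^2=me^{2(x-N)/n},$$
where $e^N=\omega_n(m/\pi)^{n/2}\sim(e/2)^{n/2}(\pi n)^{-1/2}$. Also put
$$b=N-\sqrt n\log n,\qquad\eta=(\log n)^2/n,\qquad\theta=(\log n)^{-2}.$$
Let $\mathcal N_L(V)$ count the nonzero $v\in L$ with $\omega_n|v|^n\le V$. For a random variable, $\|\cdot\|$ denotes the $L^2$ norm.

For integrable $f$, let $\mathcal Sf(L)=\sum_{v\in L\setminus0}f(v)-\int f$. For Schwartz $f$, Poisson summation gives $\mathcal Sf(L^*)=\mathcal S\hat f(L)$. For real even $f,g\in L^1\cap L^2$, formula (1) gives
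$$\mathbb E\,\mathcal Sf\,\mathcal Sg=2\sum_{\substack{p,q\ge1\\(p,q)=1}}\int f(pv)g(qv)\,dv=2\langle f,g\rangle+O(2^{-n/2}\|f\|_2\|g\|_2).\tag{5}$$
For a weight $h:\mathbb R\to\mathbb R$, set
$$f_h(v)=2^{-1/2}e^{-x/2}h(x),\qquad S[h]=\mathcal Sf_h(L),\qquad S^*[h]=\mathcal Sf_h(L^*).$$
Then $2\|f_h\|_2^2=\|h\|_2^2$, so $\|S[h]\|\le2\|h\|_2$.

**Lemma 4.** If $h,g$ vanish on $(b,\infty)$ and have $L^2$ norm at most one, then
$$\mathbb E\,S[h]S[g]=\langle h,g\rangle+O(1/n),\qquad\mathbb E\,S[h]S^*[g]=O(1/n).$$

*Proof.* The first claim is (5). For the second, by approximation and (5), it suffices to bound $\langle f_h,\hat f_g\rangle$.

Both $f_h$ and $f_g$ are supported in the ball of radius $r$, where $2\pi r^2=\frac n2e^{-2\log n/\sqrt n}\le\nu(1-n^{-1/2})$. The Hankel formula for radial Fourier transforms and Cauchy–Schwarz give
$$|\langle f_h,\hat f_g\rangle|\le\pi r^2\max_{0\le z\le2\pi r^2}|J_\nu(z)|.$$
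Kapteyn's inequality [DLMF, 10.14.5] implies $|J_\nu(\nu t)|\le\exp(-\nu(1-t^2)^{3/2}/3)$ for $0\le t\le1$. So the right side is at most $n\exp(-cn^{1/4})$. ∎

Define a norm, invariant under the Fourier transform, by
$$\|f\|_\star=\|f\|_4+\|\hat f\|_4+2^{-n/24}\|f\|_2 .$$
Beckner's inequality [B] states that $\|\hat f\|_4\le(16/27)^{n/8}\|f\|_{4/3}$. The ball $\{x\le N\}$ has volume at most $(e/2)^{n/2}$, and $8e<27$. So Hölder's inequality gives
$$\|f\|_\star\le\|f\|_4+e^{-cn}\|f\|_2\qquad\text{if }\operatorname{supp}f\subset\{x\le N\}.\tag{6}$$

**Lemma 5.** Let $f_1,\dots,f_4$ be real even Schwartz functions with $f_i(0)=\int f_i=0$. The joint fourth cumulant of the variables $\mathcal Sf_i$ is $O(\prod_i\|f_i\|_\star)$.

*Proof.* Apply (1) with $k=4$. A term vanishes if a row of $A$ is zero or lies outside the span of the other rows. This disposes of rank 4.

In rank 1, the rows are nonzero integers $a_i$. Hölder's inequality bounds the term by $\prod|a_i|^{-n/4}\|f_i\|_4$.

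In rank 3, the sublattice is $a^\perp\cap\mathbb Z^4$, with $a$ primitive and all $a_i\ne0$. By Fourier inversion the term equals $\int\prod\hat f_i(a_i\xi)\,d\xi$, which is bounded by $\prod|a_i|^{-n/4}\|\hat f_i\|_4$. Both bounds sum to $O(\prod\|f_i\|_\star)$.

In rank 2, the sublattice is determined by the minors $p_{ij}$ of $A$. There are three cases.

*Two pairs of parallel rows.* The sublattice splits as a direct sum. These terms add up to exactly the three products of covariances subtracted in the cumulant.

*No parallel rows.* Cauchy–Schwarz bounds the term by $|p_{12}p_{34}|^{-n/2}\prod\|f_i\|_2$, and likewise for the other two pairings. So it is bounded by $\prod_{i<j}|p_{ij}|^{-n/6}\prod\|f_i\|_2$. The relation $p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0$ prevents all minors from being $\pm1$. The total is therefore $O(2^{-n/6}\prod\|f_i\|_2)$.

*Exactly one parallel pair.* After reordering and a change of basis, the rows are $(\alpha,0),(\beta,0),(\gamma,d),(\gamma',d')$, with $\alpha\beta dd'\neq0$ and $p=\gamma d'-\gamma'd\ne0$. Integrating over $z_2$ gives the convolution $f_3(d\,\cdot)*f_4(d'\cdot)$ evaluated at $pz_1/(dd')$. Hölder and Plancherel bound the term by
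$$|\alpha\beta dd'|^{-n/4}|p|^{-n/2}\,\|f_1\|_4\|f_2\|_4\|\hat f_3\|_4\|\hat f_4\|_4 .$$
The coefficient is at most $\prod_{i<j,\ p_{ij}\ne0}|p_{ij}|^{-n/8}$, which has bounded sum. ∎

## 4. Gaussian approximation of the long vectors

Call $h$ *admissible* if it vanishes on $(b,\infty)$, is a multiple of $e^{x/2}$ on $(-\infty,0]$, has $\|h\|_2\le1$, and has total variation at most 4. Put $\delta_a=n^{-1/2}+e^{-a/10}$.

**Proposition 6.** Let $1\le a\le b$. Let $W,Z$ be $k$-vectors whose entries are of the form $S[h]$ or $S^*[h]$ with $h$ admissible. Suppose the weights of $W$ vanish on $(a,\infty)$ and those of $Z$ vanish on $(-\infty,a]$.

Form $G$ from $Z$ by replacing $S[h]$ with $\int h\,dB$ and $S^*[h]$ with $\int h\,dB^*$. Here $B,B^*$ are independent Brownian motions, independent of $L$.

Then for $0<\rho\le1$, the laws of $(W,Z)$ and $(W,G)$ have a coupling in which the sup-norm distance exceeds $\rho$ with probability at most $Ck^2\rho^{-2}\delta_a$.

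*Proof.* **The Laplacian.** Let $A_1,\dots,A_D$ be an orthonormal basis of the traceless symmetric matrices, so $D=(n-1)(n+2)/2$. Let $X_\alpha$ denote differentiation along $e^{tA_\alpha}$, both on $\mathbb R^n$ and on the space of lattices. Put
$$\Delta=\frac{1}{n(n-1)}\sum_\alpha X_\alpha^2,\qquad\mathcal D(F,F')=\frac1{n(n-1)}\sum_\alpha X_\alpha F\,X_\alpha F'.$$
Suppose $f_h$ is smooth, compactly supported and constant near $0$. With $\xi=v/|v|$ and $h^\bullet=h'-h/2$, we have
$$X_\alpha f_h=n\langle A_\alpha\xi,\xi\rangle f_{h^\bullet}.$$
On the sphere, $n\langle A_\alpha\xi,\xi\rangle$ has mean zero and second moment $2n/(n+2)$. Its fourth moment is at most $C$, by comparison with a Gaussian quadratic form. Hence
$$\|X_\alpha f_h\|_2\le C\|h^\bullet\|_2,\qquad\|X_\alpha f_h\|_4^4\le C\int(h^\bullet)^4e^{-x}dx.\tag{7}$$
The operator $\Delta$ preserves radial functions, and $\int h^\bullet g^\bullet=\int(h'g'+hg/4)$. Integration by parts therefore gives $-\Delta f_h=f_{h/4-h''}$, and so
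$$-\Delta S[h]=S[h/4-h''].$$
The same holds for $S^*$, since $(e^{tA}L)^*=e^{-tA}L^*$ for symmetric $A$.

**Concentration of $\mathcal D$.** Let $T$ be $S[g]$ or $S^*[g]$, and let $F$ be $S[h]$ or $S^*[h]$. Assume $f_g,f_h$ are as above and supported in $\{x\le N\}$.

The variable $X_\alpha F$ is $\mathcal S$ applied to $X_\alpha f_h$ or to $-\widehat{X_\alpha f_h}$, evaluated at $L$, and similarly for $T$. So Lemma 5 applies to these derivatives.

Since $T$ and $F$ are rotation invariant, $\mathbb E\,X_\alpha T\,X_\beta F$ defines an $SO(n)$-invariant bilinear form on traceless symmetric matrices. It is therefore a multiple of $\delta_{\alpha\beta}$. The same holds for the pairs $(T,T)$ and $(F,F)$. Expanding the variance into cumulants and products of covariances gives
$$\sqrt{\operatorname{Var}\mathcal D(T,F)}\le\frac Cn\|g^\bullet\|_2\|h^\bullet\|_2+C\max_\alpha\|X_\alpha f_g\|_\star\,\max_\alpha\|X_\alpha f_h\|_\star.\tag{8}$$

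**Smoothing and inverting $\Delta$.** Let $\tau=1/n+e^{-a/5}\asymp\delta_a^2$. Convolve each weight $h$ with a standard mollifier supported in $[-\tau,\tau]$, obtaining $\tilde h$. Denote the corresponding statistics by $\tilde W,\tilde Z$. Bounded variation gives
$$\|h-\tilde h\|_2\le C\tau^{1/2},\qquad\|\tilde h^\bullet\|_2\le C\tau^{-1/2},\qquad\|\tilde h^\bullet\|_4\le C\tau^{-3/4}.$$
Moreover, $\tilde h^\bullet=0$ on $(-\infty,-1)$.

For the weight $h_i$ of $Z_i$, the function $g=e^{-|\cdot|/2}*\tilde h_i$ solves $g/4-g''=\tilde h_i$. Multiply it by a smooth cutoff that passes from 1 to 0 on $[N-1,N]$, and call the result $g_i$. Since $g$ decays like $e^{-(x-b)/2}$ beyond $b$,
$$\|g_i/4-g_i''-\tilde h_i\|_2\le1/n,\qquad\|g_i^\bullet\|_2+\|g_i^\bullet\|_\infty\le C .$$
Also $g_i^\bullet=0$ on $(-\infty,a-1)$.

Let $T_i$ be $S[g_i]$ or $S^*[g_i]$, matching $Z_i$. Then $\|\Delta T_i+\tilde Z_i\|\le2/n$. For any entry $F$ of $(W,Z)$, the estimates (6)–(8) give
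$$\sqrt{\operatorname{Var}\mathcal D(T_i,\tilde F)}\le C\tau^{-1/2}/n+C(e^{-a/4}+e^{-cn})\tau^{-3/4}\le C\delta_a .$$

Invariance of Haar measure gives $\mathbb E[-\Delta T_i\cdot\Psi]=\mathbb E\,\mathcal D(T_i,\Psi)$ for smooth $\Psi$ with $\Psi,X_\alpha\Psi\in L^2$. Thus $\mathbb E\,\mathcal D(T_i,\tilde F)=\mathbb EZ_iF+O(\delta_a)$. Writing $\Sigma$ for the covariance matrix of $G$ and using Lemma 4, we obtain
$$\|\mathcal D(T_i,\tilde Z_j)-\Sigma_{ij}\|+\|\mathcal D(T_i,\tilde W_j)\|\le C\delta_a.\tag{9}$$

**Interpolation.** Let $\phi(w,z)$ be smooth, with first and second partial derivatives bounded by $C\rho^{-2}$. Put $Y_t=(\tilde W,\sqrt t\,\tilde Z+\sqrt{1-t}\,G)$. Integration by parts, the chain rule and (9) give
$$\mathbb E[\tilde Z_i\,\partial_{z_i}\phi(Y_t)]=\sqrt t\sum_j\Sigma_{ij}\,\mathbb E\,\partial_{z_i}\partial_{z_j}\phi(Y_t)+O(k\rho^{-2}\delta_a).$$
Gaussian integration by parts gives the same identity for $G_i$, with $\sqrt{1-t}$ in place of $\sqrt t$ and no error. Hence $\frac d{dt}\mathbb E\phi(Y_t)=O(k^2\rho^{-2}\delta_at^{-1/2})$. Integrating and removing the smoothing,
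$$|\mathbb E\phi(W,Z)-\mathbb E\phi(W,G)|\le Ck^2\rho^{-2}\delta_a .$$

For a closed set $\mathcal A$, let $\mathcal A^\rho$ be its $\rho$-neighbourhood in the sup norm. Convolving $1_{\mathcal A^{\rho/2}}$ with a product mollifier gives such a $\phi$ with $1_{\mathcal A}\le\phi\le1_{\mathcal A^\rho}$. Therefore
$$\mathbb P((W,Z)\in\mathcal A)\le\mathbb P((W,G)\in\mathcal A^\rho)+Ck^2\rho^{-2}\delta_a .$$
By Strassen's theorem [St], this inequality for all closed $\mathcal A$ yields the coupling. ∎

*Remark.* Take $a=\frac12\log V$ and $h=V^{-1/2}e^{x/2}1_{(a,\log V]}$. Proposition 6 shows that $(\mathcal N_L(V)-V)/\sqrt{2V}$ is asymptotically standard normal whenever $V\to\infty$ and $V\le e^{0.15n}$. For balls, this extends the central limit theorem of [StS1] to exponential volumes.

**Corollary 7.** Let $1\le a<a'\le b$ and $\sigma(\varepsilon)=\min(\varepsilon^{-1/2},\sqrt{a'})$. One can couple $L$ with a Haar-random lattice $L'$ and Brownian motions $B,B^*$, where $L',B,B^*$ are mutually independent, so that the following holds outside an event of probability $(\log n)^C\delta_a$.

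We have $\mathcal N_L(1)=\mathcal N_{L'}(1)$ and, for all $\varepsilon\in[0,\frac12]$,
$$\big|S[e^{-\varepsilon x}1_{(0,a]}](L)-S[e^{-\varepsilon x}1_{(0,a]}](L')\big|\le\theta\sigma(\varepsilon),$$
$$\Big|S[h1_{(a,a']}](L)-\int_a^{a'}h\,dB\Big|\le\theta\sigma(\varepsilon)\quad\text{for }h=e^{-\varepsilon x}\text{ and }h=e^{-\varepsilon(a'-x)}.$$
The same statements hold for $L^*,L'^*,B^*$.

*Proof.* Let $\lambda$ range over $\frac12,\frac14,\dots,\lambda_0$, where $1/(4a')<\lambda_0\le1/(2a')$. Given $\varepsilon$, take the least such $\lambda\ge\varepsilon$. Then $\lambda^{-1/2}\le2\sigma(\varepsilon)$. With $q_p(t)=t^pe^{-t}/p!$, expand
$$e^{-\varepsilon x}=\sum_{p\ge0}(1-\varepsilon/\lambda)^pq_p(\lambda x).$$
Either $1-\varepsilon/\lambda\le\frac12$, or $\lambda=\lambda_0$ and $q_p(\lambda x)\le2^{-p}$ on $[0,a']$. Use the same expansion with $a'-x$ in place of $x$.

Truncate at $p_0=\lceil10\log n\rceil$. By (5) and the triangle inequality, the supremum over $\varepsilon$ of each truncation error has $L^2$ norm at most $n^{-5}$. The same is true of the Wiener integrals. So these errors are all at most $1/n$ with probability $1-O(n^{-8})$.

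The functions $\sqrt\lambda\,q_p(\lambda x)$ and $\sqrt\lambda\,q_p(\lambda(a'-x))$, restricted to the relevant intervals, are admissible. So is $e^{x/2}1_{x\le0}$, whose statistic is $(\mathcal N_L(1)-1)/\sqrt2$. Apply Proposition 6 to these $O(\log^2n)$ weights with $\rho=\theta/(4p_0+4)$. Extend the coupling to $L$ and $(L',B,B^*)$ using conditional distributions. ∎

## 5. An approximate functional equation

Write $s=m+u$ and $\varepsilon=2u/n$, and set
$$\Lambda(L,s)=\pi^{-s}\Gamma(s)E(L,s),\qquad K(s)=\sqrt2\,\pi^{-s}\Gamma(s)\,\omega_n^{2s/n},$$
$$P(L,\varepsilon)=S[e^{-\varepsilon x}1_{x\le b}](L).$$
Riemann's theta splitting gives, for $0<s<n/2$,
$$\Lambda(L,s)=H(L,s)+H(L^*,n/2-s),\qquad H(L,s)=\mathcal S\Big[\int_1^\infty e^{-ty}t^{s-1}dt\Big](L).$$
In particular, $\Lambda(L,s)=\Lambda(L^*,n/2-s)$.

Put $\gamma(s)=\Gamma(s)m^{-s}$. Then $K(s)=\sqrt2\,\gamma(s)e^{N(1/2+\varepsilon)}$ and $(\log\gamma)'(s)=\log(s/m)+O(1/s)$. Stirling's formula gives $K(m)\asymp2^{-m}n^{-3/4}$. It also follows that
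$$\begin{aligned}K(s)&=(1+o(1))e^{N\varepsilon}K(m)&&(|u|\le\log^2n),\\ K(s)&\ge ce^{N\varepsilon}K(m)&&(0\le u\le m+1).\end{aligned}\tag{10}$$
In these ranges $K$ varies by a bounded factor on unit intervals.

**Lemma 8.** Outside an event of probability $O(n^{-2/5})$, the following hold, and they also hold with $L$ and $L^*$ exchanged.

(a) For all $|\varepsilon|\le\eta$,
$$|\Lambda(L,s)-K(s)P(L,\varepsilon)-K(n/2-s)P(L^*,-\varepsilon)|\le n^{0.46}K(m).$$

(b) For all $\eta\le\varepsilon<\frac12$, we have $\Lambda(L,s)/K(s)\ge P(L,\varepsilon)-1/n$. If $\mathcal N_{L^*}(1)=0$, then also $\Lambda(L,s)/K(s)\le P(L,\varepsilon)+1/n$.

*Proof.* Since $K(s)P(L,\varepsilon)=\mathcal S[\Gamma(s)y^{-s}1_{x\le b}]$, we have $|H(L,s)-K(s)P(L,\varepsilon)|\le\mathcal R(s)$, where
$$\mathcal R(s)=\int_1^\infty|\mathcal S[e^{-ty}1_{x>b}]|\,t^{s-1}dt+\int_0^1|\mathcal S[e^{-ty}1_{x\le b}]|\,t^{s-1}dt .$$
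The measure $e^{-2ty}dv$ has mass $(2t)^{-2m}$. After normalization, $2ty$ has the Gamma distribution with shape $2m$.

Put $q=e^{2(N-b)/n}$ and $w=t/q$. By (5), each Siegel transform in $\mathcal R$ has norm at most $2(2t)^{-m}$. For $t\notin[1,q]$, Chernoff's bound improves this by the factor $(we^{1-w})^m$. Minkowski's inequality therefore gives, for $-\log^2n\le u\le m+1$,
$$\|\mathcal R(s)\|\le2^{1-m}\Big(\int_1^qt^{u-1}dt+q^ue^m\gamma(s)\Big)\le Cn^{1/4}(\log n)\,e^{-\varepsilon b}K(s).\tag{11}$$
The last step uses $\log q=2\log n/\sqrt n$, $e^m\gamma(s)\ge c/\sqrt n$ and $q^u=e^{\varepsilon(N-b)}$.

The function $\mathcal R$ is convex, so its maximum on an interval is attained at an endpoint. Hence $\|\sup_{|\varepsilon|\le\eta}\mathcal R\|\le Cn^{1/4}(\log n)K(m)$. Chebyshev's inequality, applied to $L$ and $L^*$, proves (a).

For (b), cover the range of $s$ by unit intervals. Convexity and (11) give
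$$\Big\|\sup_{\eta\le\varepsilon<1/2}\mathcal R(s)/K(s)\Big\|\le n^2e^{-\eta b}\le e^{-c\log^2n}.$$
It remains to bound $H(L^*,n/2-s)$, where $n/2-s\le m$.

Its part from $\{x>0\}$ is at most $\int_1^\infty|\mathcal S[e^{-ty}1_{x>0}](L^*)|\,t^{m-1}dt$ in absolute value. Since $x>0$ implies $y>m/2$, the same Chernoff argument bounds the norm of this integral by $C2^{-m}\le nK(m)$.

Its part from $\{x\le0\}$ is at least $-\int_{x\le0}\Gamma(m)y^{-m}dv=-\sqrt2K(m)$, and is negative if $\mathcal N_{L^*}(1)=0$.

Finally, $K(m)/K(s)\le e^{-c\log^2n}$ by (10). Chebyshev's inequality proves (b). ∎

## 6. Two probability estimates

From now on, $a=5\log n$ and $T=b-a$. For a standard Brownian motion $\beta$, put $U(\varepsilon)=\int_0^\infty e^{-\varepsilon t}d\beta(t)$.

In the variable $\log\varepsilon$, the process $\sqrt{2\varepsilon}\,U(\varepsilon)$ is stationary Gaussian with correlation $\operatorname{sech}(t/2)$. The same process arises from the power series $\sum_{j\ge0}g_jz^j$ with independent standard Gaussian coefficients, after normalizing and substituting $z=\tanh(t/2)$.

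FitzGerald, Tribe and Zaboronski [FTZ] proved that this series has no zero in $[-1+2\delta,1-2\delta]$ with probability asymptotic to a positive constant times $\delta^{3/8}$ as $\delta\to0$. The exponent was found independently by Poplavskyi and Schehr [PS]. This interval has $t$-length $2\log(1/\delta)+o(1)$, so
$$\mathbb P\big(U\le0\text{ on }[\varepsilon_1,\varepsilon_2]\big)\asymp(\varepsilon_1/\varepsilon_2)^{3/16}\qquad(0<\varepsilon_1\le\varepsilon_2).\tag{12}$$

**Lemma 9.** (a) For $A=\pm10$ and $1/n\le\varepsilon_1\le\varepsilon_2\le1$,
$$\mathbb P\big(\sqrt\varepsilon\,U(\varepsilon)\le A\theta\text{ on }[\varepsilon_1,\varepsilon_2]\big)\asymp(\varepsilon_1/\varepsilon_2)^{3/16}.$$

(b) With probability at least $c\eta^{3/16}/\log^2n$, both of the following hold:
$$\sqrt\varepsilon\,U(\varepsilon)\le-10\theta\qquad(\eta\le\varepsilon\le\tfrac12),$$
$$\max\Big(\int_0^Te^{-\varepsilon t}d\beta,\ \int_0^Te^{-\varepsilon(T-t)}d\beta\Big)\le-\eta^{-1/2}\qquad(0\le\varepsilon\le\eta).$$

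*Proof.* (a) Write $p(A)$ for the probability at level $A\theta$. Add to $d\beta$ the drift $g(t)=10e\theta\,t^{-1/2}1_{[1/4,n]}(t)$. This raises $\sqrt\varepsilon\,U(\varepsilon)$ by at least $10\theta$ for all $\varepsilon\in[1/n,1]$.

The Cameron–Martin formula and Hölder's inequality give
$$p(A+10)\le p(A)^{1/(1+\theta)}e^{\|g\|_2^2/(2\theta)}\le Cp(A)^{1/(1+\theta)}.$$
Use this with $A=0$ and $A=-10$. The claim follows from monotonicity, (12), and $p(0)^\theta\ge c$.

(b) The integral $\int_0^Te^{-\varepsilon t}d\beta$ is the average of $\beta(\min(t,T))$ over an exponential time $t$ of rate $\varepsilon$. Suppose that $\beta\le\eta^{-1/2}$ on $[0,1/\eta]$ and $\beta\le-5\eta^{-1/2}$ on $[1/\eta,T]$. Then for $0\le\varepsilon\le\eta$ the integral is at most $(1-6/e)\eta^{-1/2}\le-\eta^{-1/2}$.

By scaling and the reflection principle, this path event has probability at least $c(\eta T)^{-1/2}\ge c/\log n$. Time reversal gives the same bound for the second integral. All the Wiener integrals involved have nonnegative covariances. So Slepian's inequality bounds the joint probability below by the product of the three probabilities. ∎

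Put
$$Q_L(t)=S[1_{(0,t]}](L),\qquad Y_L(\varepsilon)=S[e^{-\varepsilon x}1_{(0,a]}](L).$$
Integration by parts gives $Y_L(\varepsilon)=e^{-\varepsilon a}Q_L(a)+\varepsilon\int_0^ae^{-\varepsilon t}Q_L(t)\,dt$. Hence, by (5),
$$\sup_{-\eta\le\varepsilon\le1/2}|Y_L(\varepsilon)|\le J(L):=2|Q_L(a)|+\int_0^a|Q_L|,\qquad\mathbb EJ(L)^2\le C\log^3n.\tag{13}$$

**Lemma 10.** With probability at least $c(\log n)^{-4}$, we have $\mathcal N_L(1)=\mathcal N_{L^*}(1)=0$ and $Y_L,Y_{L^*}\le1$ on $[0,\frac12]$.

*Proof.* Let $a_1=\frac12\log n$. In the Poisson model of Theorem 3, $Q(t)$ is a centred martingale of variance $t$, independent of the points in $[0,1]$. The one-sided Kolmogorov inequality gives
$$\mathbb P\Big(\sup_{t\le a_1}Q(t)\le\tfrac14\Big)\ge\frac1{1+16a_1}.$$
Take the coupling of Corollary 7 for the pair $(a_1,a)$. Apply Theorem 3 to $L'$ with $V=\sqrt n$. With probability at least $c/\log^2n$, both $L'$ and $L'^*$ satisfy $\mathcal N(1)=0$ and $\sup_{t\le a_1}Q(t)\le\frac14$.

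Independently, with probability at least $c/\log^2n$, both $B-B(a_1)$ and $B^*-B^*(a_1)$ stay below $\frac14$ on $[a_1,a]$.

If these events occur and the coupling succeeds, integration by parts gives $Y_L,Y_{L^*}\le\frac12+2\theta\sqrt a\le1$. The coupling fails with probability at most $n^{-1/20}(\log n)^C$, which is negligible. ∎

## 7. Proofs of Theorems 1 and 2

Take the coupling of Corollary 7 for the pair $(a,b)$. Define $U,U^*$ from the Brownian motions $\beta(t)=B(a+t)-B(a)$ and $\beta^*(t)=B^*(a+t)-B^*(a)$. We have
$$\sup_{\eta\le\varepsilon\le1/2}\Big|\int_T^\infty e^{-\varepsilon t}d\beta\Big|\le\int_T^\infty e^{-\eta t}|\beta(t)-\beta(T)|\,dt,$$
and the right side has mean at most $e^{-c\log^2n}$.

Therefore, outside an exceptional event of probability $O(n^{-2/5})$:

- the conclusions of Corollary 7 and Lemma 8 hold;
- these tails are at most $1/n$, for both $\beta$ and $\beta^*$;
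- $J(L),J(L^*)\le n^{0.4}$.

We work outside this event, and use the decomposition
$$P(L,\varepsilon)=S[e^{-\varepsilon x}1_{x\le0}]+Y_L(\varepsilon)+S[e^{-\varepsilon x}1_{(a,b]}].\tag{14}$$
The first term is at least $-\sqrt2/(1-2\varepsilon)$, with equality if $\mathcal N_L(1)=0$.

### Lower bound in Theorem 1

Suppose that $L'$ satisfies the event of Lemma 10, and that $\beta,\beta^*$ both satisfy the event of Lemma 9(b). By independence, this has probability at least $c\eta^{3/8}(\log n)^{-8}$, which is much larger than $n^{-2/5}$.

Then $\mathcal N_L(1)=\mathcal N_{L^*}(1)=0$. We show that $\Lambda(L,s)<0$ for $0\le\varepsilon<\frac12$.

For $\eta\le\varepsilon<\frac12$, (14) gives
$$P(L,\varepsilon)\le1-\sqrt2+(2-10e^{-\varepsilon a})\,\theta\varepsilon^{-1/2}+1/n .$$
The term containing $\theta$ is negative if $\varepsilon\le1/a$, and is at most $2\theta\sqrt a=o(1)$ otherwise. Thus $P(L,\varepsilon)\le-\frac13$, and Lemma 8(b) gives $\Lambda(L,s)<0$.

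For $0\le\varepsilon\le\eta$, recall that $\eta^{-1/2}=\sqrt n/\log n$. Then (14) gives
$$P(L,\varepsilon)\le2\theta\sqrt b-e^{-\eta a}\eta^{-1/2}\le-\frac{\sqrt n}{2\log n},$$
$$P(L^*,-\varepsilon)\le J(L^*)+e^{\varepsilon b}\big(\theta\sqrt b-\eta^{-1/2}\big)<0 .$$
By Lemma 8(a) and (10),
$$\Lambda(L,s)\le K(m)\big(n^{0.46}-c\sqrt n/\log n\big)<0.$$

So $\Lambda(L,s)<0$ on $[n/4,n/2)$. The same argument applies to $L^*$, and the functional equation then covers $(0,n/4]$. This proves the lower bound.

### Upper bound in Theorem 1

Suppose that $E(L,\cdot)<0$ on $(0,n/2)$. The same then holds for $L^*$. Put $J=3+J(L')+J(L'^*)$, which is independent of $(U,U^*)$. Lemma 8(b) and (14) give
$$e^{-\varepsilon a}\max\big(U(\varepsilon),U^*(\varepsilon)\big)\le J+2\theta\varepsilon^{-1/2}\qquad(\eta\le\varepsilon\le\tfrac14).$$
Let $M$ be the power of two with $M/2<J\le M$. Then both $\sqrt\varepsilon\,U$ and $\sqrt\varepsilon\,U^*$ are at most $10\theta$ on $[\eta,\theta^2/M^2]$.

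For fixed $M$, Lemma 9(a) and the independence of $U,U^*$ bound the probability of this by $C(\eta M^2/\theta^2)^{3/8}$. The bound holds trivially if the interval is empty. By (13), $\mathbb P(J>M/2)\le CM^{-2}\log^3n$. The probability in Theorem 1 is therefore at most
$$O(n^{-2/5})+C\sum_{M=2^j,\ j\ge0}\frac{\log^3n}{M^2}\Big(\frac{\eta M^2}{\theta^2}\Big)^{3/8}\le n^{-3/8}(\log n)^C.\qquad∎$$

### Proof of Theorem 2

Let $u$ range over a fixed compact set, so that $\varepsilon=O(1/n)$. The first term of (14) is uniformly bounded in probability, because its test function is dominated by the integrable function $e^{-3x/4}1_{x\le0}$. The second term is $o(\sqrt n)$.

Corollary 7 approximates the third term by $\int_a^be^{-\varepsilon x}dB$, with error $O(\theta\sqrt n)$. For negative $\varepsilon$, use the reversed weight and $e^{|\varepsilon|b}=O(1)$. The same applies to $L^*$.

Lemma 8(a) and (10) now give, uniformly in $u$ and in probability,
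$$\frac{\omega_n^{-2s/n}E(L,s)}{\sqrt2}=\frac{\Lambda(L,s)}{K(s)}=\int_a^be^{-\varepsilon x}dB(x)+\int_a^be^{-\varepsilon(2N-x)}dB^*(x)+o(\sqrt n).$$
Divide by $\sqrt n$. Substitute $t=x/n$ in the first integral and $t=(2N-x)/n$ in the second. We have $a/n\to0$, while $b/n$ and $N/n$ both tend to $(1-\log2)/2$. So the two independent integrals converge to the two halves of $\int_0^{1-\log2}e^{-2ut}dB(t)$. The convergence is uniform in $u$, by integration by parts and continuity of Brownian paths. ∎
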